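\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\ido}{\mathrm{I}\Delta_0}
\newcommand{\ba}{\mathrm{I}\Delta_0+\Omega_1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}

\title{Dirichlet's theorem on primes in progressions\\ in bounded arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

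\begin{document}
\maketitle

\begin{abstract}
We show that the bounded arithmetic theory $\ba$ proves Dirichlet's theorem: for all coprime $a$ and $q$, there are arbitrarily large primes congruent to $a$ modulo $q$. The modulus is universally quantified, and the theory proves a quasipolynomial bound on the least such prime.

The proof needs only approximate counting. It combines Selberg's formula with a linearity test, and it handles the exceptional character by sieving a binary quadratic form, which is supplied by a counting proof of Gauss's theorem on genera. As an application, $\ba$ proves the three-square theorem.
\end{abstract}

\section{Introduction}

How much number theory can be proved without exponentiation is one of the oldest questions about weak arithmetic; see \cite{macintyre}. It is usually asked about $\ido$, the theory of induction for bounded formulas, and about its extension $\ba$ by the totality of $x^{\log x}$. The latter is a notational variant of Buss's theory $T_2$.

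Paris, Wilkie and Woods \cite{pww} showed that $\ba$ proves a weak pigeonhole principle, and deduced that it proves the existence of arbitrarily large primes. Berarducci and Intrigila \cite{bi} used the same principle to obtain the four-square theorem. Parts of the theory of quadratic forms were developed in $\ba$ by D'Aquino and Macintyre \cite{dm} and by Bovenzi and D'Aquino \cite{bd}. Je\v{r}\'abek \cite{jerabek:abelian} proved quadratic reciprocity from an additional principle of counting modulo $2$.

Dirichlet's theorem on primes in arithmetic progressions is a natural next case. Like the prime number theorem \cite{cd}, it has been studied in theories where exponentiation is total \cite{cegielski, avigad}. As far as we know, its provability in $\ba$ has remained open.

There are two obstacles. Firstly, by Parikh's theorem \cite{parikh}, a proof in $\ba$ must bound the least prime in a reduced class modulo $q$ by a quasipolynomial function of $q$. The usual proofs give no such bound, so one is led to prove a weak form of Linnik's theorem \cite{linnik}. Secondly, the theory has no known way of counting large sets exactly. It can count them up to a relative error of $1/\mathrm{polylog}(q)$ \cite{jerabek:hashing}, but this is too coarse for the orthogonality of characters, where $\varphi(q)$ terms have to cancel. It is also too coarse for the usual evaluation of the mean of $\sum_{d\mid n}\chi(d)$ for a real character $\chi$, because the elementary lower bound on that mean is only of order $q^{-1/2}$.

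In this paper, we prove Dirichlet's theorem in $\ba$, for all moduli at once. More precisely, the theory proves that if $W$ exceeds a fixed constant and $q\le 2^{W-3}$, then every reduced class modulo $q$ contains a prime between $2^W$ and $2^{W^9}$ (Theorem \ref{thm:main}).

The proof has three parts. Suppose that the class of $a$ contains no prime in the given range. Selberg's formula \cite{selberg} then forces the density of primes on the reduced classes to be close to $1-\sigma$, where $\sigma$ is a $\pm1$-valued function that passes the linearity test of Blum, Luby and Rubinfeld \cite{blr}. This gives a real character $\chi$ such that $\chi(a)=1$ and $\chi(p)=-1$ for almost all primes $p$ in a long range. Next, we find a binary quadratic form, of the discriminant attached to $\chi$, that represents $a$ modulo $q$. The existence of such a form is often deduced from Dirichlet's theorem itself, while Gauss's proof relies, for positive discriminants, on cycles of forms that can be exponentially long. We count lattice points in thin triangles instead. Finally, we sieve the values of the form. Since few primes split, most of the values that survive are prime.

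Much of this outline is familiar from number theory. Granville \cite{granville} derived from Selberg's formula the dichotomy between equidistribution and a subgroup of index~$2$. Versions of it that are uniform in $q$ appear in the proofs of Linnik's theorem in \cite{ghs, mmt}. The idea of treating the exceptional case as a sieve problem of small dimension is due to Friedlander and Iwaniec \cite[Chapter 24]{fi}, \cite{fi:irregular}. Our contribution is an argument in which every step tolerates the errors of approximate counting.

Section \ref{sec:prelim} sets up approximate summation and the necessary algebra. In Section \ref{sec:forms}, we prove the results on quadratic forms. We construct the exceptional character in Section \ref{sec:character}, and in Section \ref{sec:sieve} we carry out the sieve and complete the proof.

\section{Preliminaries}\label{sec:prelim}

For background on bounded arithmetic, see \cite[Chapter V]{hp}. We work in a model $M$ of $\ba$. Integers, primes and rationals are those of $M$. \emph{Definable} means $\Delta_0$-definable with parameters, and all definable sets and functions are assumed to be bounded. Constants implicit in the $O$ notation are standard and absolute.

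A number $n$ is \emph{small} if $2^n$ exists. By $\Omega_1$, the small numbers are closed under multiplication. Definable sequences of small length are coded in $M$, and they have exact sums and products. We freely use prime factorization, the Chinese remainder theorem, Hensel's lemma, and linear algebra over $\mathbb{F}_2$ in small dimension. For $n\ge1$, we let $j(n)$ be the number $j$ such that $n$ lies in the interval $B_j=[2^j,2^{j+1})$.

Throughout the proofs, $W$ is a nonstandard small number, and
\[\delta=W^{-1000}.\]
Note that $W^c<2^W$ for every standard $c$. All objects that we count have codes below $2^{W^c}$ for some standard $c$.

\paragraph{Approximate sums.}
We rely on the following result.

\begin{theorem}[Je\v{r}\'abek {\cite[Section 3]{jerabek:hashing}}]\label{thm:counting}
Let $n$ and $1/\varepsilon$ be small. One can assign a number $\#X$ to each definable $X\subseteq[0,2^n)$ so that $\#X_u$ is a definable function of $u$ for every definable family $(X_u)$, $\#\emptyset=0$, $\#\{x\}=1$, and
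\[\#(X\cup Y)=(1+O(\varepsilon))(\#X+\#Y)\]
whenever $X$ and $Y$ are disjoint.
\end{theorem}

In the notation of \cite{jerabek:hashing}, $\#X$ is the least $s$ such that $X\precsim_\varepsilon s$, and the last property combines the theorems on unions and on disjoint unions. These are stated there for $\Sigma^b_1$ sets in a fragment of $T_2$. They relativize to all bounded formulas in the full theory.

\begin{lemma}\label{lem:sums}
To each definable rational-valued function $w\ge0$ on a definable set $X$ one can assign a rational $\sum_{x\in X}w(x)\ge0$, definably in any parameters, so that the following hold up to a factor $1+O(\delta)$.
\begin{enumerate}[(a)]
\item The sum agrees with the exact sum if $X$ is listed by a sequence of small length. Moreover, $\sum_{x<m}1=m$ and $\sum_{x<m}x=m(m-1)/2$.
\item The sum is monotone, additive and homogeneous in $w$.
\item A sum over pairs agrees with both iterated sums.
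\item The sum is invariant under definable bijections.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n$ exceed the lengths of all codes involved, and let $\varepsilon=\delta/n$. Call a definable nonnegative function on the dyadic subintervals of $[0,2^n)$ \emph{almost additive} if its value on each interval is $1+O(\varepsilon)$ times the sum of its values on the two halves. If $A$ and $A'$ are almost additive and $A\le A'$ on singletons, then induction on the length of an interval gives $A\le(1+O(n\varepsilon))A'$ everywhere.

Extend $w$ by $0$ outside $X$, take $L$ so large that $\lfloor Lw(x)\rfloor=(1+O(\delta))Lw(x)$ for all $x$, and put
\[\sum_{x\in I}w(x)=\frac1L\,\#\{(x,i): x\in I,\ i<\lfloor Lw(x)\rfloor\}.\]
This is almost additive in $I$. Its value on $\{x\}$ is $(1+O(\delta))w(x)$, by the comparison above applied to the variable $i$. Each of (a)--(c) now compares two almost additive functions, obtained by restricting $x$ to $I$. In (c), agreement on singletons follows from the same comparison in the second variable. To get (d), apply (c) to the graph of the bijection.
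\end{proof}

All long sums below are understood in this sense, and from now on $\#X$ means $\sum_{x\in X}1$. A sum with terms of both signs is the difference of its positive and negative parts. For such sums, the rules hold with an additive error of $O(\delta)$ times the sum of the absolute values. We omit errors coming from Lemma \ref{lem:sums} when they are absorbed by a displayed error term.

\paragraph{Logarithms.}
Let $k=W^{1100}$ and $\lambda(n)=j(n^k)/k$. Then $\lambda$ is monotone, and $\lambda(mn)=\lambda(m)+\lambda(n)+O(1/k)$. For $n<2^{W^{10}}$, define $\log n$ as the sum of $\lambda(p)$ over the prime factors $p$ of $n$, with multiplicity. Thus $\log n=\lambda(n)+O(\delta)$. It follows that $\log mn=\log m+\log n$, that $\log 2=1$, and that
\begin{equation}\label{eq:log}
\log m\le\log n+O(\delta)\quad\text{whenever } m\le(1+2^{-W})n.
\end{equation}
Let $\Lambda(n)=\log p$ if $n>1$ is a power of the prime $p$, and $\Lambda(n)=0$ otherwise. The classical argument of Chebyshev and Mertens survives approximation.

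\begin{lemma}\label{lem:mertens}
For $1\le x\le 2^{W^9}$, we have $\sum_{n\le x}\Lambda(n)/n=\log x+O(1)$.
\end{lemma}

\begin{proof}
Let $L(x)=\sum_{n\le x}\log n$. Grouping the terms by the intervals $(x/2^{i+1},x/2^i]$ gives $L(x)=x\log x+O(x)$. Changing the order of summation gives $L(x)=\sum_{d\le x}\Lambda(d)\lfloor x/d\rfloor+O(x)$, since $\delta\log x\le1$. Hence
\[\sum_{x<d\le2x}\Lambda(d)\le L(2x)-2L(x)+O(x)=O(x).\]
So $\sum_{d\le x}\Lambda(d)=O(x)$, and we may replace $\lfloor x/d\rfloor$ by $x/d$ above.
\end{proof}

\paragraph{Hilbert symbols.}
For an odd prime $p\nmid u$, let $\leg up$ be $1$ if $u$ is a square modulo $p$, and $-1$ otherwise. Each coset of the nonzero squares is in definable bijection with $[1,(p-1)/2]$. By Lemma \ref{lem:sums} there are exactly two cosets, so the symbol is multiplicative (cf.~\cite{bi}). For $a=p^ru$ and $b=p^su'$ with $p\nmid uu'$, we define
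\begin{align*}
(a,b)_p&=\leg{-1}{p}^{rs}\leg up^{s}\leg{u'}p^{r}\qquad\text{for odd } p,\\
(a,b)_2&=(-1)^{(u-1)(u'-1)/4+r(u'^2-1)/8+s(u^2-1)/8}.
\end{align*}
We let $(a,b)_\infty$ be $-1$ if $a,b<0$, and $1$ otherwise. The letter $v$ ranges over the primes and $\infty$. The symbols are symmetric and bimultiplicative, and they extend to nonzero rationals. They satisfy
\begin{equation}\label{eq:norm}
(a,x^2-ay^2)_v=1\quad\text{whenever } x^2-ay^2\ne0.
\end{equation}
To check this, assume that $a$ is a squarefree integer and that $x,y$ are coprime integers. For odd $p$, distinguish cases according to whether $p$ divides $a$ and $x^2-ay^2$. For $p=2$, the claim is trivial if $a\equiv1\pmod 8$. Otherwise $8\nmid x^2-ay^2$, and it is a finite check modulo $32$.

\paragraph{Quadratic fields.}
For a fundamental discriminant $\Delta\ne1$, let $K=\mathbb{Q}(\sqrt\Delta)$ and $\OO=\mathbb{Z}[(\Delta+\sqrt\Delta)/2]$. We write $\N$ for the norm and a bar for conjugation. Ideals are nonzero, integral unless called fractional, and coded by bases in Hermite normal form. We use the following facts.
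\begin{itemize}
\item We have $\fa\bar\fa=(\N\fa)$. The fractional ideals form a group with unique factorization, on which the norm is multiplicative.
\item A prime $p$ ramifies if $p\mid\Delta$. It splits if $\Delta$ is a nonzero square modulo $p$ (for $p=2$, if $\Delta\equiv1\bmod 8$). Otherwise, it is inert.
\item The map $\alpha\mapsto\N\alpha/\N\fa$ is an integral quadratic form on $\fa$. It has discriminant $\Delta$, so it is primitive.
\end{itemize}
The textbook proofs for quadratic fields use only Euclid's algorithm and induction on the norm, with numbers of polynomial size, so they are valid in $M$.

\section{Quadratic forms: reciprocity and genera}\label{sec:forms}

In this section, we attach a discriminant to each real character $\chi$ modulo $q$, and we show that every $a$ with $\chi(a)=1$ is represented modulo $q$ by a form of that discriminant.

We first need reciprocity, without the counting principle used in \cite{jerabek:abelian}. We follow Tate's version \cite[\S11]{milnor} of Gauss's first proof \cite{gauss}. The only change is in the final estimate, which we take over a longer range so that it tolerates approximation.

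\begin{lemma}\label{lem:reciprocity}
For all nonzero rationals $a,b$, we have $\prod_v(a,b)_v=1$.
\end{lemma}

\begin{proof}
Write $c(a,b)$ for the product. It is bimultiplicative, $c(-1,-1)=1$, and $c(u,1-u)=c(u,-u)=1$ by (\ref{eq:norm}). If the lemma fails, there is a least prime $p$ such that $c(a,p)=-1$ for some $a$ that is $-1$ or a prime $\le p$. This $p$ is nonstandard, because the lemma is true. By minimality, $c(a,b)=1$ whenever $a$ and $b$ involve only primes below $p$.

Let $0<|a|,|b|,|a'|<p$ and $ab=a'+pr$, so that $|r|<p$. We claim that $c(a',p)=c(a,p)c(b,p)$. This is clear if $r=0$. Otherwise, let $u=a'/(ab)$. Then $1-u=pr/(ab)$, so $1=c(u,1-u)=c(u,p)$, as claimed.

Thus $c(\cdot,p)$, restricted to $0<|a|<p$, defines a homomorphism from $\mathbb{F}_p^\times$ to $\{\pm1\}$. It is nontrivial by the choice of $p$ and the equality $c(p,p)=c(-1,p)$. Hence it is the Legendre symbol, which means that $\prod_{v\ne p}(a,p)_v=1$ for $0<|a|<p$. Taking $a=-1$ and $a=2$, we get $p\equiv1\pmod8$. Taking odd primes $a$, we see that $p$ is a square modulo every odd prime below $p$.

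Let $m=(p-1)/2$ and $h(i)=i^2+i-(p-1)/4$, so that $4h(i)=(2i+1)^2-p\ne0$. Let $d\le2m$ be a prime power. By Hensel's lemma, $h$ has a root $i_0$ modulo $d$, and $2i_0+1$ is coprime to $d$. At least $\lfloor 2m/d\rfloor$ integers $i\in[-m,m)$ are congruent to $i_0$. Replace each negative one by $-1-i$, which does not change $h(i)$. This gives $\lfloor 2m/d\rfloor$ distinct $i\in[0,m)$ such that $d\mid h(i)$. Applying Section \ref{sec:prelim} with $W=j(p)+1$, we obtain
\[\sum_{i<m}\log|h(i)|\ \ge\ \sum_{d\le2m}\Lambda(d)\left\lfloor\frac{2m}d\right\rfloor\ =\ \sum_{i<m}\log\bigl((2i+1)(2i+2)\bigr),\]
up to an error $O(\delta mW)$. But if $i\ge\sqrt p$, then $0<4h(i)\le(2i+1)(2i+2)$, so the term on the left is smaller than the term on the right by at least $1$. The remaining terms on the left contribute $O(W\sqrt p)$. Hence $m=O(W\sqrt p)$, which is false.
\end{proof}

The next lemma is Legendre's theorem; see \cite{bd} for another version in $\ba$. We recall the descent from \cite[Chapter IV]{serre} to make the bounds visible.

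\begin{lemma}\label{lem:legendre}
Let $a,b$ be nonzero integers such that $a$ is not a square and $(a,b)_v=1$ for all $v$. Then $b=x^2-ay^2$ for some rationals $x,y$.
\end{lemma}

\begin{proof}
It suffices to show the following by induction on small $L$. If $a,b$ are squarefree, $|ab|<2^L$, and all $(a,b)_v$ equal $1$, then $x^2=ay^2+bz^2$ has a nonzero integer solution with $|x|,|y|,|z|\le2^{2L^2}$.

We may assume that $|a|\le|b|$ and $a,b\ne1$. Then $|b|\ge2$, because $(-1,-1)_\infty=-1$. By hypothesis, $a$ is a square modulo each prime factor of $b$. So $t^2-a=bb'u^2$ for some $t$ with $|t|\le|b|/2$ and some squarefree $b'$. The integer $|b'|u^2$ is at most $|b|/4+1$, hence at most $|b|/2$. By (\ref{eq:norm}), all $(a,b')_v$ equal $1$. If $(x,y,z)$ is a solution for $(a,b')$, then $(tx+ay,\,x+ty,\,b'uz)$ is a solution for $(a,b)$, and it is larger by a factor of at most $2^{L+1}$.
\end{proof}

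\begin{lemma}\label{lem:character}
Let $8\mid q$, and let $\chi\colon(\mathbb{Z}/q)^\times\to\{\pm1\}$ be a nontrivial definable homomorphism. There is a fundamental discriminant $\Delta\ne1$ dividing $q$ such that $\chi(n)=\prod_{\ell\mid\Delta}(n,\Delta)_\ell$ for all $n$ coprime to $q$, where $\ell$ ranges over primes. A prime $p\nmid q$ splits in $\mathbb{Q}(\sqrt\Delta)$ if and only if $\chi(p)=1$.
\end{lemma}

\begin{proof}
By the Chinese remainder theorem and Hensel's lemma, $\chi$ is a product of symbols $\leg{\cdot}{\ell}$ for some odd primes $\ell\mid q$ and a character modulo $8$. The latter is $(\cdot,\Delta_2)_2$ for some $\Delta_2\in\{1,-4,8,-8\}$. Let $\Delta$ be the product of $\Delta_2$ and the numbers $\pm\ell\equiv1\pmod4$ for the primes $\ell$ that occur. The formula for $\chi(n)$ follows from the definition of the symbols. Lemma \ref{lem:reciprocity} then gives $\chi(p)=(p,\Delta)_p=\leg\Delta p$.
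\end{proof}

For the rest of the section, let $\Delta\neq1$ be a fundamental discriminant with $|\Delta|\le2^W$. We identify $x+y\sqrt\Delta$ with the point $(x,y)$, so that a fractional ideal $\fc$ is a lattice of covolume $\N\fc/2$. Let $\theta=2^{-2W}$, and define
\[C(\tau)=\{(x,y): x>0,\ |y|\le\tau x\},\qquad T(R,\tau)=\{(x,y)\in C(\tau): x\le R\}.\]
On the cone $C(\theta)$ we have $\N\alpha=(1+O(2^{-W}))x^2$, whatever the sign of $\Delta$. This lets us treat real and imaginary fields together, with no reference to units.

\begin{lemma}\label{lem:lattice}
Let $\fc$ be a fractional ideal, let $\theta/4\le\tau\le\theta$, and let $R^2\ge2^{8W}\N\fc$. Then each coset of $\fc$ in $K$ has $(1+O(\delta))\,2\tau R^2/\N\fc$ points in $T(R,\tau)$.
\end{lemma}

\begin{proof}
Every nonzero $\alpha=(x,y)\in\fc$ satisfies $\N\fc\le|\N\alpha|\le|\Delta|(x^2+y^2)$. Extend a shortest vector of $\fc$ to a reduced basis. The product of the two lengths is at most twice the covolume, so both vectors have squared length at most $|\Delta|\N\fc$. Hence the half-open parallelogram $\Pi$ that they span has diameter at most $2^{-W}\tau R$.

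Take a grid $\frac1m\mathbb{Z}^2$ containing the coset. The grid points of $\Pi$ are in definable bijection with the quotient of the grid by $\fc$. By the Hermite normal form, that quotient is in definable bijection with an interval of length $m^2\N\fc/2$. The translates of $\Pi$ by the points to be counted are disjoint. Their union lies between two triangles homothetic to $T(R,\tau)$, with ratios $1+O(2^{-W})$. Summing column by column, we see that each of these triangles contains $(1+O(\delta))m^2\tau R^2$ grid points. The lemma follows by division.
\end{proof}

Let $t$ be the number of prime factors of $\Delta$. The \emph{genus} of an ideal $\fa$ is the vector $((\N\fa,\Delta)_\ell)_{\ell\mid\Delta}$ in $\{\pm1\}^t$. It is multiplicative in $\fa$. For every other $v$ we have $(\N\fa,\Delta)_v=1$, because $\N\fa$ is positive and has even valuation at the inert primes. So, by Lemma \ref{lem:reciprocity}, the entries of a genus have product $1$.

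The converse is Gauss's theorem on the existence of genera. Our proof is a counting version of his comparison between the kernel and the cokernel of squaring on the class group.

\begin{theorem}\label{thm:genera}
Every vector in $\{\pm1\}^t$ whose entries have product $1$ is the genus of an ideal of norm at most $2^{10W^2}$.
\end{theorem}

\begin{proof}
Let $X=2^{10W}$, let $\mathcal I$ be the set of ideals of norm at most $X$, and let $I=\#\mathcal I$. Let $r$ be the dimension over $\mathbb{F}_2$ of the span of the genera of members of $\mathcal I$. Each vector in the span is the genus of a product of at most $t\le W$ members of $\mathcal I$. It therefore suffices to show that $r\ge t-1$.

Let $P$ be the number of pairs $(\fa,\fa')\in\mathcal I^2$ with equal genera. The span is in definable bijection with $[0,2^r)$, so the Cauchy--Schwarz inequality gives $P\ge(1-O(\delta))I^2/2^r$. To bound $P$ from above, we consider the set
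\[Q=\{(\fa,\fa',\fb,\alpha)\in\mathcal I^3\times C(\theta): \fa\fa'\fb^2=(\alpha)\}.\]
By Lemma \ref{lem:lattice}, for each fractional ideal $\fc$ and each $\tau\in[\theta/4,\theta]$ we have
\begin{equation}\label{eq:cone}
\#\{\alpha\in\fc\cap C(\tau):\N\alpha\le X\N\fc\}=(1+O(\delta))\,2\tau X.
\end{equation}
Fixing $\fa',\fb$ and taking $\fc=\fa'\fb^2$, we get $\#Q=(1+O(\delta))\,2\theta XI^2$.

Now fix $\fa,\fa'\in\mathcal I$ with equal genera. By Lemma \ref{lem:legendre}, $\N(\fa\fa')=\N\gamma$ for some $\gamma\in K$. The fractional ideal $\fa\fa'(\gamma)^{-1}$ has norm $1$, so it equals $\bar\fb_1\fb_1^{-1}$, where $\fb_1$ is its denominator. Thus $\fa\fa'\fb_1^2=(\alpha_1)$ for $\alpha_1=\pm\gamma\N\fb_1$. We choose the sign so that $\alpha_1+\bar\alpha_1\ge0$. Let $n=\N\alpha_1$, which is positive. For rational $s$, we have
\[\alpha_1(\bar\alpha_1+s)^2=n(\alpha_1+\bar\alpha_1+2s)+(s^2-n)\alpha_1.\]
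If $s>0$ and $s^2$ is close enough to $n$, this lies in $C(\theta/10)$. So there are a fractional ideal $\fb_0$ and $\alpha_0\in C(\theta/10)$ such that $\fa\fa'\fb_0^2=(\alpha_0)$.

Let $d$ be one of the $2^t$ positive squarefree divisors of $\Delta$, and let $\fd$ be the ideal with $\fd^2=(d)$. Take any $\beta\in(\fb_0\fd)^{-1}\cap C(2\theta/5)$ with $\N\beta\le X/\N(\fb_0\fd)$. Then
\[(\fa,\ \fa',\ \beta\fb_0\fd,\ d\alpha_0\beta^2)\in Q.\]
Indeed, the product of points with slopes $s$ and $s'$ has slope $(s+s')/(1+\Delta ss')$, so $d\alpha_0\beta^2\in C(\theta)$.

Different pairs $(d,\beta)$ give different quadruples. To see this, suppose that $d\beta^2=d'\beta'^2$. Then $\beta/\beta'$ has a rational square. It also has a positive first coordinate, since it is a positive multiple of $\beta\bar\beta'$. So it is a positive rational, which forces $d=d'$ and $\beta=\beta'$.

By (\ref{eq:cone}), it follows that $\#Q\ge(1-O(\delta))\,P\cdot2^t\cdot\frac45\theta X$. Comparing the estimates, we obtain $2^{t-r}\le\frac52+O(\delta)<4$, so $r\ge t-1$.
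\end{proof}

\begin{corollary}\label{cor:form}
Let $q\le2^W$, $\chi$ and $\Delta$ be as in Lemma \ref{lem:character}, and let $\chi(a)=1$. Then there are an ideal $\fc$ with $\N\fc\le2^{10W^2}$ and $\alpha_*\in\fc$ such that $\N\alpha_*/\N\fc\equiv a\pmod q$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:genera}, there is such a $\fc$ with genus $((a,\Delta)_\ell)_{\ell\mid\Delta}$. The form on $\fc$ is primitive, so it takes a value $u=\N\alpha/\N\fc$ coprime to $q$. Let $b\equiv a/u\pmod q$. By (\ref{eq:norm}), we have $(b,\Delta)_\ell=1$ for all $\ell\mid\Delta$. It suffices to find $\beta\in\OO$ with $\N\beta\equiv b\pmod q$, for then we can take $\alpha_*=\alpha\beta$. Squares are norms, so by Hensel's lemma and the Chinese remainder theorem we need only work modulo odd primes $\ell\mid q$ and modulo $8$.

If $\ell\mid\Delta$, then $b$ is a square modulo $\ell$. If $\ell\nmid\Delta$, it is enough to find one norm that is a nonresidue. Either $-\Delta=\N\sqrt\Delta$ is a nonresidue, or $x^2-\Delta y^2$ takes the same values modulo $\ell$ as $x^2+y^2$. In the latter case, these values include the least nonresidue.

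If $\Delta$ is odd, the norm form is $x^2+xy+\frac{1-\Delta}4y^2$, and it takes all odd values modulo $8$. If $\Delta=4m$ with $m$ odd, then $(b,\Delta)_2=1$ means that $b$ is $1$ or $1-4m$ modulo $8$. If $\Delta=4m$ with $m$ even, it means that $b$ is $1$ or $1-m$ modulo $8$. All of these are values of $x^2-my^2$.
\end{proof}

\section{The exceptional character}\label{sec:character}

We now study what happens when a progression has no primes in a long range. Fix $q\le2^W$, and put
\[V=W^2,\qquad U=W^8,\qquad J=W^9,\qquad z=2^{W^6},\qquad\eta=W^{-4}.\]
Let $G=(\mathbb{Z}/q)^\times$ and $\varphi=\#G$. For functions on $G$, we write $\E f=\varphi^{-1}\sum_gf(g)$ and $(f*f')(g)=\varphi^{-1}\sum_hf(h)f'(g/h)$. Congruences in this section are modulo $q$.

\begin{theorem}\label{thm:exceptional}
Let $a\in G$, and suppose that there is no prime $p\equiv a$ with $2^V\le p<2^J$. Then there is a nontrivial definable homomorphism $\chi\colon G\to\{\pm1\}$ such that $\chi(a)=1$ and
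\[\sum_{z\le p<2^U,\ \chi(p)=1}\frac1p=O(1/W).\]
\end{theorem}

The proof uses Selberg's function $\Lambda_2(n)=\Lambda(n)\log n+\sum_{de=n}\Lambda(d)\Lambda(e)$. For $g\in G$, let
\[c_j(g)=\varphi\sum_{n\in B_j,\ n\equiv g}\frac{\Lambda_2(n)}n.\]
We first show that these sums hardly depend on $g$. This can be done without evaluating any sum of the M\"obius function $\mu$.

\begin{lemma}\label{lem:selberg}
If $V\le j<J$ and $g,g'\in G$, then $c_j(g)=c_j(g')+O(W^3)$.
\end{lemma}

\begin{proof}
We have $\Lambda_2(n)=\sum_{dm=n}\mu(d)\log^2m$, up to $O(\delta)$ times the sum of the absolute values of the terms. If $n$ has at most two prime factors, this is a direct computation. Otherwise, fix three of them, and arrange the squarefree divisors of $n$ in groups of eight that differ only at those three primes. Each group contributes a third difference of a quadratic polynomial, which is $0$.

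Consider the pairs $(d,m)$ with $dm\in B_j$ and $dm\equiv g$. If the smaller coordinate is $k$, then the other one lies in a given class and in an interval of length $2^j/k\ge q$. So there are $O(j2^j/q)$ such pairs. Hence
\[c_j(g)=\varphi\sum_{dm\in B_j,\ dm\equiv g}\frac{\mu(d)\log^2m}{dm}+O(\delta J^3),\]
and the same expression with absolute values inside the sum is $O(J^3)$.

For each $m\le2^{2W}$ there are $O(2^j/(mq))$ values of $d$. Together, these terms contribute $O(W^3)$.

For the other terms, fix $d<2^{j+1-2W}$ coprime to $q$. Then $m$ ranges over the elements of the class $g/d$ in an interval above $2^{2W}$ that does not depend on $g$. Match each such $m$ with the element $m'$ of the class $g'/d$ in $[m,m+q)$. By (\ref{eq:log}), matched terms agree up to a factor $1+O(\delta)$, so their differences add up to $O(\delta J^3)$. For each $d$, only $O(1)$ terms of either sum are unmatched, and each has size $O(\varphi J^2/2^j)$. These add up to $O(2^{-W}J^2)$.
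\end{proof}

Let $\rho=1-1/U$. Then $\rho^J\le2^{-W}$, and $\rho^j\ge1/4$ for $j<U$. We measure the density of primes in a class by two functions:
\[F(g)=\frac\varphi U\sum_{\substack{2^V\le n<2^J\\ n\equiv g}}\frac{\Lambda(n)\rho^{j(n)}}n,\qquad
F_2(g)=\frac\varphi{U^2}\sum_{\substack{2^V\le n<2^J\\ n\equiv g}}\frac{\Lambda(n)\rho^{j(n)}\log n}n.\]
Since $J=WU$, we have $F_2(g)=O(WF(g))$ for all $g$.

\begin{lemma}\label{lem:density}
The following hold, for all $g\in G$.
\begin{enumerate}[(a)]
\item $\E F=1+O(\eta)$ and $\E F_2=1+O(\eta)$.
\item $0\le F(g)\le2+O(\eta)$.
\item $F_2(g)+(F*F)(g)=2+O(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m_j$ and $c_j$ be the sums of $\Lambda(n)/n$ and $\Lambda_2(n)/n$, respectively, over the $n\in B_j$ coprime to $q$. Powers of the primes dividing $q$ contribute $O(W)$ to the sum in Lemma \ref{lem:mertens}, so $\sum_{i<j}m_i=j+O(W)$ for $j\le J$. It follows that for $W\le j\le J$, each of the two parts of $\Lambda_2$ contributes $j^2/2+O(jW)$ to $\sum_{i<j}c_i$. Summing by parts over $V\le j<J$, we get
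\begin{gather*}
\sum\rho^jm_j=U+O(V),\qquad\sum j\rho^jm_j=U^2+O(UV),\\
\sum\rho^jc_j=2U^2+O(UV),\qquad\sum\frac{\rho^jc_j}j=2U+O(V),\qquad\sum\frac{c_j}j=O(J).
\end{gather*}
The same estimates hold over $2V\le j<J$. The first two give (a).

Averaging Lemma \ref{lem:selberg} over $g'$ gives $c_j(g)=c_j+O(W^3)$. For $n\in B_j$ we have $\Lambda(n)\le(1+O(\delta))\Lambda_2(n)/j$, and $\sum1/j=O(W)$. Hence
\[F(g)\le\frac{1+O(\delta)}U\sum\frac{\rho^j(c_j+O(W^3))}j=2+O(W^4/U),\]
which is (b). Without the weights $\rho^j$, the same computation gives
\begin{equation}\label{eq:unweighted}
\varphi\sum_{2^V\le n<2^J,\ n\equiv g}\frac{\Lambda(n)}n=O(J).
\end{equation}

For (c), we start from
\[U^{-2}\sum_{2V\le j<J}\rho^jc_j(g)=2+O(\eta)\]
and split $\Lambda_2$ into its two parts. The first part gives $F_2(g)$, except for the terms with $n<2^{2V}$, which add up to $O(F(g)V/U)=O(\eta)$. The second part gives
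\[\frac\varphi{U^2}\sum_{2^{2V}\le de<2^J,\ de\equiv g}\frac{\Lambda(d)\Lambda(e)\rho^{j(de)}}{de}.\]
Replacing $j(de)$ by $j(d)+j(e)$ changes this by $O(1/U)$. The result is the same expression as $(F*F)(g)$, except that the latter is summed over $d,e\in[2^V,2^J)$. The two ranges differ in two kinds of pairs. Those with $d<2^V$ or $e<2^V$ contribute $O(V/U)$, by Lemma \ref{lem:mertens} for the smaller factor and (b) for the larger one. Those with $de\ge2^J$ contribute $O(2^{-W}J^2)$, by Lemma \ref{lem:mertens} and (\ref{eq:unweighted}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exceptional}]
Only proper prime powers contribute to $F_2(a)$. There are $O(j2^{j/2})$ of them in $B_j$, and $\varphi=O(2^W)$, so $F_2(a)=O(\eta)$.

Let $\psi=1-F$. By Lemma \ref{lem:density}, we have
\[|\psi|\le1+O(\eta),\qquad\E\psi=O(\eta),\qquad\psi*\psi=1-F_2+O(\eta).\]
In particular, $(\psi*\psi)(a)=1+O(\eta)$, which implies $\E|\psi|\ge1-O(\eta)$. Let $\sigma(g)$ be $1$ if $\psi(g)\ge0$, and $-1$ otherwise. Then $\E|\sigma-\psi|=O(\eta)$. Consequently, $\E\sigma=O(\eta)$, and $\sigma*\sigma=1-F_2+O(\eta)$ at every point.

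On the set where $\sigma=1$, we have $F=\sigma-\psi$. Hence $\E(F\mathbf 1_{\sigma=1})=O(\eta)$, and so $\E(F_2\mathbf 1_{\sigma=1})=O(\kappa)$, where $\kappa=W\eta=W^{-3}$. It follows that
\[\E\bigl(\sigma\cdot(\sigma*\sigma)\bigr)=\E\sigma+\E F_2-2\,\E(F_2\mathbf 1_{\sigma=1})+O(\eta)=1-O(\kappa).\]
In other words, $\sigma(gh)=\sigma(g)\sigma(h)$ outside a set of pairs of density $O(\kappa)$.

We now apply the majority argument of \cite{blr}. Fix $g$. Outside a set of pairs $(h,h')$ of density $O(\kappa)$, we have
\[\sigma(gh)\sigma(h')=\sigma(ghh')=\sigma(h)\sigma(gh').\]
So the function $h\mapsto\sigma(gh)\sigma(h)$ takes a single value $\chi(g)$ outside a set of density $O(\kappa)$. The function $\chi$ is definable by approximate counting. Given $g$ and $g'$, there is an $h$ such that
\[\chi(gg')\sigma(h)=\sigma(gg'h)=\chi(g)\sigma(g'h)=\chi(g)\chi(g')\sigma(h),\]
so $\chi$ is a homomorphism. If $\chi(g)\ne\sigma(g)$, then $\sigma(gh)\ne\sigma(g)\sigma(h)$ for most $h$. Therefore $\chi=\sigma$ outside a set of density $O(\kappa)$.

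In particular, $\E\chi=O(\kappa)$, so $\chi$ is nontrivial. Next,
\[\chi(a)=(\chi*\chi)(a)+O(\delta)=(\sigma*\sigma)(a)+O(\kappa)=1+O(\kappa),\]
so $\chi(a)=1$. Finally, $\E(F\mathbf 1_{\chi=1})=O(\kappa)$, because $F$ is bounded. By the definition of $F$, this gives
\[\sum_{2^V\le p<2^U,\ \chi(p)=1}\frac{\log p}p=O(\kappa U)=O(W^5).\]
The theorem follows, since $\log z=W^6$.
\end{proof}

\section{Dirichlet's theorem}\label{sec:sieve}

We are ready to prove the main result.

\begin{theorem}\label{thm:main}
There is a standard $W_0$ such that $\ba$ proves the following. If $W\ge W_0$ is small, $1\le q\le2^{W-3}$, and $a$ is coprime to $q$, then there is a prime $p\equiv a\pmod q$ with $2^W<p<2^{W^9}$.

In particular, $\ba$ proves that for all $q\ge1$, all $a$ coprime to $q$, and all $x$, there is a prime $p>x$ with $p\equiv a\pmod q$.
\end{theorem}

The second statement follows from the first by taking $W$ large enough. By compactness, it suffices to prove the first in every model $M$ for every nonstandard small $W$. After choosing $a$ odd and replacing $q$ by $8q$, we may assume that $8\mid q$ and $q\le2^W$. We keep the parameters of Section \ref{sec:character}, and we suppose towards a contradiction that there is no prime $p\equiv a\pmod q$ with $2^V\le p<2^J$.

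\paragraph{The set to be sieved.}
Take $\chi$ from Theorem \ref{thm:exceptional}, $\Delta$ from Lemma \ref{lem:character}, and $\fc,\alpha_*$ from Corollary \ref{cor:form}. Put
\[Y=2^{U-1},\qquad\mathcal A=(\alpha_*+q\fc)\cap T(Y,\theta),\qquad A=\frac{2\theta Y^2}{q^2\N\fc}.\]
For $\alpha\in\mathcal A$, let $\fn(\alpha)$ be the ideal $\alpha\fc^{-1}$. Since $0<\N\alpha\le2Y^2$, we have
\begin{equation}\label{eq:values}
\N\fn(\alpha)\equiv a\pmod q\qquad\text{and}\qquad\N\fn(\alpha)<2^{2U}.
\end{equation}
In particular, $\fn(\alpha)$ is coprime to $q$. Below, $\fd,\fe,\fp,\fs$ denote ideals coprime to $q$, with $\fp$ prime.

The elements of $\alpha_*+q\fc$ that lie in $\fc\fd$ form a coset of $q\fc\fd$. So Lemma \ref{lem:lattice} gives
\begin{equation}\label{eq:level}
\#\{\alpha\in\mathcal A:\fd\mid\fn(\alpha)\}=(1+O(\delta))\frac A{\N\fd}\qquad\text{for }\N\fd\le2^{U+W^7}.
\end{equation}
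Let $H$ be the sum of $1/\N\fd$ over this range. An ideal of norm $n$ is determined by a divisor of $n$, which records its exponent at one chosen prime ideal above each split prime. So $H$ is bounded by the square of a harmonic sum, and $H=O(U^2)=O(W^{16})$.

Call an ideal \emph{rough} if it has no prime factor of norm below $z$. Define
\[S_\fd=\#\{\alpha\in\mathcal A:\fd\mid\fn(\alpha)\text{ and }\fn(\alpha)\fd^{-1}\text{ is rough}\},\qquad S=S_{(1)}.\]

\paragraph{The sieve.}
We use Brun's pure sieve, but only to compare $S_\fd$ with $S$. This spares us the evaluation of a long Euler product.

\begin{lemma}\label{lem:brun}
If $\N\fd\le2^U$, then $S_\fd=\bigl(S+O(W^{-100}A)\bigr)/\N\fd$.
\end{lemma}

\begin{proof}
For $i\le W$, let $\mathcal E_i$ be the set of products of $i$ distinct ideals $\fp$ of norm below $z$, and let $H_i=\sum_{\fe\in\mathcal E_i}1/\N\fe$. All members of $\mathcal E_i$ have norm at most $2^{W^7}$. If an ideal has exactly $r$ distinct prime factors in $\mathcal E_1$, then lexicographic ranking gives a definable bijection between its divisors in $\mathcal E_i$ and an interval of length $\binom ri$. Moreover,
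\[\Bigl|\mathbf 1_{r=0}-\sum_{i<W}(-1)^i\binom ri\Bigr|\le\binom rW.\]
Apply this to $\fn(\alpha)\fd^{-1}$, and sum over all $\alpha\in\mathcal A$ with $\fd\mid\fn(\alpha)$. By (\ref{eq:level}) for the ideals $\fd\fe$, we get
\[S_\fd=\frac A{\N\fd}\Bigl(\sum_{i<W}(-1)^iH_i+O(\delta H+H_W)\Bigr).\]
Each member of $\mathcal E_W$ has $2^W$ ordered factorizations into two ideals, so $H_W=O(2^{-W}H^2)$. Thus the error term is $O(W^{-100})$. The alternating sum does not depend on $\fd$, so the lemma follows by comparison with $\fd=(1)$.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $S\ge W^{-17}A$.
\end{lemma}

\begin{proof}
For $\alpha\in\mathcal A$, let $\fs(\alpha)$ be the largest divisor of $\fn(\alpha)$ whose prime factors all have norm below $z$. By Lemma \ref{lem:brun}, the number of $\alpha$ with $\N\fs(\alpha)\le2^U$ is $O(H(S+W^{-100}A))$.

To count the other $\alpha$, let $h(\alpha)$ be the sum of $\log\N\fp$ over the pairs $(\fp,i)$ such that $i\ge1$, $\N\fp<z$, $\N\fp^i\le2^Uz$, and $\fp^i\mid\fn(\alpha)$. If $\N\fs(\alpha)>2^U$, then $h(\alpha)\ge U-1$. Indeed, either all prime powers dividing $\fs(\alpha)$ are counted, or the counted powers of a single $\fp$ already reach a norm above $2^U$. On the other hand, (\ref{eq:level}) and Lemma \ref{lem:mertens} give
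\[\sum_{\alpha\in\mathcal A}h(\alpha)=O\Bigl(A\sum_{\N\fp<z}\frac{\log\N\fp}{\N\fp}\Bigr)=O(AW^6).\]
So only $O(A/W^2)$ elements $\alpha$ have $\N\fs(\alpha)>2^U$. Since $\#\mathcal A=(1+O(\delta))A$, we conclude that $A=O(W^{16}(S+W^{-100}A))$, and the lemma follows.
\end{proof}

\paragraph{Finding the prime.}
It remains to see that most of the rough ideals $\fn(\alpha)$ have prime norm.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\fn(\alpha)$ is rough and that its norm is not prime. Then one of three cases occurs.
\begin{enumerate}[(i)]
\item $\fn(\alpha)=(1)$. Then $\N\alpha=\N\fc$, so both coordinates of $\alpha$ are $O(\sqrt{\N\fc})$. There are $O(\N\fc)$ such $\alpha$.

\item $\fn(\alpha)$ is divisible by an inert prime $p$. Then $p^2\ge z$ and $\alpha\in p\OO\subseteq\frac p2\mathbb{Z}^2$. The triangle $T(Y,\theta)$, which omits the origin, contains $O(Y^2/p^2)$ points of this grid. So there are $O(Y^2/\sqrt z)$ such $\alpha$ in all.

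\item $\fn(\alpha)$ is a product of at least two prime ideals, all lying above split primes. Let $\fp$ be one of least norm, and let $p=\N\fp$. Then $z\le p<2^U$ by (\ref{eq:values}), $\chi(p)=1$ by Lemma \ref{lem:character}, and $\alpha$ is counted by $S_\fp$. Lemmas \ref{lem:brun} and \ref{lem:lower} give $S_\fp=O(S/p)$. There are two ideals $\fp$ for each $p$, so by Theorem \ref{thm:exceptional} there are $O(S/W)$ such $\alpha$.
\end{enumerate}
By Lemma \ref{lem:lower}, $S\ge2^{-11W^2}Y^2$. Since $z=2^{W^6}$, the bounds in (i) and (ii) are also $O(S/W)$. Hence there is $\alpha\in\mathcal A$ such that $\fn(\alpha)$ is rough and has prime norm $p$. By (\ref{eq:values}), we have $p\equiv a\pmod q$ and $2^V\le z\le p<2^{2U}\le2^J$. This contradicts our assumption.
\end{proof}

Because the modulus in Theorem \ref{thm:main} is arbitrary, we can now use classical arguments that choose an auxiliary prime depending on the input. Here is an example.

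\begin{corollary}
$\ba$ proves that every positive integer not of the form $4^k(8m+7)$ is a sum of three squares.
\end{corollary}

\begin{proof}
It suffices to consider squarefree $n>1$ with $n\not\equiv7\pmod8$. For a prime $p$, let $c=2p$ if $n\equiv3\pmod8$, and $c=p$ otherwise. By Theorem \ref{thm:main}, we can choose $p>n$ so that $c\equiv-1$ modulo the odd part of $n$, and so that $p\equiv5\pmod8$ if $n\equiv6\pmod8$, while $p\equiv1\pmod8$ otherwise.

The definition of the symbols gives $(-1,c)_v=(n,-c)_v=1$ for $v\ne p$, and Lemma \ref{lem:reciprocity} extends this to $v=p$. By Lemma \ref{lem:legendre}, there are rationals $x,y,u,w$ with $c=x^2+y^2$ and $-c=u^2-nw^2$. Here $w\ne0$, so $nt^2$ is a sum of three integer squares for some $t\ge1$. The least such $t$ exists by bounded induction. It equals $1$, because otherwise one step of the Davenport--Cassels descent \cite[Appendix to Chapter IV]{serre} would give a smaller one.
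\end{proof}

We have not tried to optimize the exponent $9$ in Theorem \ref{thm:main}. The argument does not reach Linnik's polynomial bound, since Lemmas \ref{lem:selberg} and \ref{lem:brun} both lose powers of $W$.

\begin{question}
Is there a standard $L$ such that $\ba$ proves that every reduced class modulo any $q\ge2$ contains a prime below $q^L$?
\end{question}

\end{document}
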